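\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,amsmath}
\usepackage[colorlinks]{hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calO}{\mathcal{O}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\begin{document}

\title[Fermat equations of signature $(p,p,r)$ at safe primes]{Fermat equations of signature $(p,p,r)$ at safe primes using descent on hyperelliptic Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $q$ and $p=2q+1$ be primes, and let $5\le r<p^{1/10}$ be a prime which is a primitive root modulo $q$. We solve the generalized Fermat equation
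$$x^p+y^p=Cz^r$$
for every $C$ without prime factors congruent to $\pm1$ modulo $p$: its coprime solutions all satisfy $|xy|\le 1$. We impose no congruence on the solutions, and we assume nothing about class numbers or images of Galois representations. In particular, we treat the congruence classes of the trivial solutions, where Darmon's program relies on a conjecture.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the generalized Fermat equation
\begin{equation}\label{main-equ}
x^p+y^p=Cz^r,
\end{equation}
where $p$ and $r$ are primes and $C$ is a non-zero integer. We call a solution $(a,b,c)\in\Z^3$ \textit{primitive} if $\gcd(a,b)=1$, and \textit{trivial} if $|ab|\le1$. The trivial solution $(1,-1,0)$ is present for every $C$.

For $r=2,3$ there are Frey elliptic curves, which have been used to solve \eqref{main-equ} for $C=1$ \cite{DM} and for various other coefficients \cite{BS,BVY}. For $r\ge5$, Darmon \cite{Darmon} proposed to use Frey abelian varieties instead. Chen and Koutsianas \cite{CK} carried this out for $r=5$ and $C=1$, and excluded the solutions in which exactly one of $2$ and $5$ divides $ab$. The two remaining classes contain $(1,0,1)$ and $(1,-1,0)$. There the Frey representation may be reducible or come from a CM form, and their argument needs Darmon's big image conjecture. The same conjecture is used to remove CM forms in \cite{CPV}.

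A proof of Beal's conjecture, which contains the case $C=1$, has just been announced by OpenAI \cite{OpenAI}. We know of it through the account in \cite{AMP} and do not use it. Beal's conjecture says nothing about \eqref{main-equ} when $C$ is not an $r$th power, and these coefficients are our concern. Our main result treats infinitely many of them at once, with a bound on $p$ that does not involve $C$.

\begin{theorem}\label{main-theorem}
Let $r\ge5$, $q$ and $p=2q+1$ be primes. Suppose $p>r^{10}$ and $r$ is a primitive root modulo $q$. Let $C$ be a non-zero integer with no prime factor congruent to $\pm1$ modulo $p$. Then \eqref{main-equ} has no non-trivial primitive solutions.
\end{theorem}

The hypothesis on $C$ holds for all $0<|C|<2p-1$, and for all products of such integers. For $r=5$ it is enough that $p>10^7$. Taking $C$ to be the $r$th-power-free part of $a^p+b^p$ gives the following form of the theorem.

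\begin{corollary}
Let $p$ and $r$ be as in Theorem~\ref{main-theorem}. If $a,b$ are coprime integers with $|ab|>1$, then some prime $\ell\equiv\pm1\pmod p$ divides $a^p+b^p$ to an exponent prime to $r$.
\end{corollary}

We fall short of treating all large $p$, and it is not known that there are infinitely many safe primes $p=2q+1$. Dickson's conjecture on prime values of linear forms supplies enough of them.

\begin{corollary}\label{dickson}
Assume Dickson's conjecture. For every prime $r\ge5$ and every $C\ne0$, there are infinitely many primes $p$ for which \eqref{main-equ} has no non-trivial primitive solutions.
\end{corollary}

The earlier work closest in method is that of Mih\u ailescu \cite{Mih07}. Assuming that $r$ does not divide the relative class number of $\Q(\zeta_p)$, he showed for $C=1$ and $r<p$ that $r^2$ divides $ab(a^2-b^2)$. Under stronger hypotheses he excluded some of the resulting cases, but not the case $r^2\mid ab$. A non-existence statement for the more general equation $(x^p+y^p)/(x+y)=p^ez^r$ is proposed in his preprint \cite{Mih25}. Like the authors of \cite{AMP}, we do not rely on it.

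The proof of Theorem~\ref{main-theorem} has four ingredients.
\begin{enumerate}
\item We show that the $r$-part of the class group of $L=\Q(\zeta_{pr})$ comes from $\Q(\zeta_r,\sqrt{-p})$. It may be non-trivial, and $r$ may be irregular, but its rank is $O(r\log p)$.
\item We show that a solution is $r$-adically close to one of $(1:0)$, $(0:1)$, $(1:\pm1)$. In each case we construct from it many $L$-points on a single curve $y^2=1-\epsilon x^r$, all in one small $r$-adic disc.
\item We compute the descent map on the Jacobian of this curve in terms of the $r$-adic logarithm.
\item Most linear combinations of our points can be divided over $L$ by the power of $r$ that divides their logarithms. The quotients must have real descent classes, and the local formula shows that they do not. Having many points is what absorbs the class group.
\end{enumerate}
No computer calculation is needed.

\section{Acknowledgements}

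Several ideas used below come from other work. Dividing a global point and comparing the quotient with a Selmer group is the method of Poonen and Stoll \cite{PS,Stoll}; for Fermat curves, see also McCallum \cite{McCallum}. Making many points out of one is the idea of Dem'janenko and Manin \cite{Manin}. The use of a primitive root modulo $q$ to control class numbers of conductor $2q+1$ is found in the work of Estes \cite{Estes} and Mets\"ankyl\"a \cite{Met}; see also Jakubec \cite{Jakubec}. Proposition~\ref{congruence} adapts \cite[Theorem 2]{Mih07}. The factorization in \S\ref{case-three} is the one Kummer used in the second case of Fermat's Last Theorem.

\section{The hyperelliptic curves $y^2=1-\epsilon x^r$}

Throughout the paper, $r\ge5$ is a prime, $\xi$ is a primitive $r$th root of unity, and
$$g=(r-1)/2,\qquad \pi=\xi-\xi^{-1}.$$
For a number field $E$ and a finite set $T$ of its primes, $E(T,r)$ is the group of classes in $E^*/E^{*r}$ whose valuations outside $T$ are divisible by $r$.

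Let $E$ be a field containing $\Q(\xi)$ and let $\epsilon\in E^*$. The curve
$$\calC_\epsilon:\ y^2=1-\epsilon x^r$$
has genus $g$ and one point $\infty$ at infinity. The automorphism $(x,y)\mapsto(\xi x,y)$ makes $\Z[\xi]$ act on its Jacobian $J_\epsilon$. We use the standard descent by $\pi$.

\begin{theorem}[{\cite[\S\S2--3]{Schaefer}}]\label{descent}
The kernel of $\pi$ on $J_\epsilon$ has order $r$. There is a homomorphism $\delta:J_\epsilon(E)\to E^*/E^{*r}$, functorial in $E$, which has kernel $\pi J_\epsilon(E)$ and satisfies
$$\delta([P-P'])=\frac{1+y(P)}{1+y(P')}$$
for $P,P'\in\calC_\epsilon(E)$ with $y\ne-1,\infty$. If $E$ is a number field, $T$ contains the primes above $2r$, and $\epsilon\in E(T,r)$, then $\delta$ takes values in $E(T,r)$.
\end{theorem}

For the rest of this section, $E$ is a finite unramified extension of $\Q_r(\xi)$, with ring of integers $\calO$ and residue field $k_E$, and $\epsilon\in1+\pi^2\calO$. Put
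$$\eta_j=(1-x)^{g-j}\frac{dx}{2y}\quad(1\le j\le g),\qquad \log D=\Big(\int_D\eta_1,\dots,\int_D\eta_g\Big)\in E^g .$$
The abelian integral $\log$ is a homomorphism on $J_\epsilon(E)$, and its kernel is the finite torsion subgroup. By Theorem~\ref{descent}, the image of this subgroup under $\delta$ has order at most $r$. Between two points of an open disc in $\calC_\epsilon$, the abelian integral is computed by integrating power series term by term \cite[\S3]{KRZ}.

\begin{lemma}\label{tangent}
Let $Q=(x_0,y_0)$ and $P=(x_1,y_1)$ lie in $\calC_\epsilon(E)$, with $x_0\in\calO^*$, $x_1\equiv x_0\pmod{\pi^2}$ and $y_1\equiv y_0\pmod{r\pi^2}$. For $f\in\calO[x]$ of degree less than $g$,
\begin{align*}
\int_{[P-Q]}f\,\frac{dx}{2y}&=-\frac{y_1-y_0}{r}\Big(\frac{x_0f(x_0)}{1-y_0^2}+O(\pi)\Big),\\
\int_{\pi[P-Q]}f\,\frac{dx}{2y}&=-\frac{\pi(y_1-y_0)}{r}\Big(\frac{x_0\,(xf)'(x_0)}{1-y_0^2}+O(\pi)\Big).
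\end{align*}
\end{lemma}

\begin{proof}
On the curve we have
\begin{equation}\label{dxdy}
\frac{dx}{2y}=-\frac{x\,dy}{r(1-y^2)}.
\end{equation}
Put $y=y_0+(y_1-y_0)Z$ and $x=x_0\exp\big(\frac1r\log\frac{1-y^2}{1-y_0^2}\big)$. Both $x$ and $xf(x)/(1-y^2)$ have the form $\sum a_n\pi^{2n}Z^n/n!$ with $a_n\in\calO$. The values $Z=0,1$ give $Q,P$. As $\pi^{2n}/(n+1)!\in\pi\calO$ for $n\ge1$, integration gives the first formula. The endomorphism $\pi$ multiplies $x^{i-1}dx/2y$ by $\xi^i-\xi^{-i}=i\pi+O(\pi^2)$, which gives the second.
\end{proof}

The next proposition expresses $\delta$ in terms of $\log$.

\begin{proposition}\label{local}
There are $e_0,e_1,e_2\in k_E$ with the following property. Put
$$\wp(u)=u+e_1u^r+e_2u^{r^2}.$$
If $\lambda\in\calO^g$ and $u\in k_E$ satisfy $\lambda_1\equiv\wp(u)\pmod\pi$, then there is $D\in J_\epsilon(E)$ with $\log D=\lambda$ such that $\delta(D)$ has a representative $w$ with
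\begin{equation}\label{formula-a}
w\equiv1-\tfrac12(\epsilon-1)u^r\pmod{\pi^3}.
\end{equation}
If $\epsilon\equiv1\pmod r$, then moreover $e_2=0$ and
\begin{equation}\label{formula-b}
w\equiv1+r(e_0u^r-\lambda_1-\dots-\lambda_g)\pmod{\pi^r}.
\end{equation}
If $\epsilon\in\Q_r(\xi)$, then $e_1,e_2$ lie in $\F_r$ and depend only on $\epsilon$.
\end{proposition}

\begin{proof}
Put $\Delta=z^{2r}+\epsilon(1-z^2)^r$. Then
$$\Delta=1+(\epsilon-1)(1-z^{2r})+rh,\qquad h\in\calO[z^2],\quad\deg_zh\le2r-2.$$
So $\Delta\equiv1\pmod{\pi^2}$, and
$$P(z)=\big(1-z^{-2},\,z^{-r}\sqrt\Delta\big),\qquad P(0)=\infty,$$
parametrizes an open disc of radius greater than $1$ in $\calC_\epsilon$. On this disc $\eta_j=z^{2j-2}\Delta^{-1/2}dz$. Let $I_j(z)$ be the primitive of $\eta_j$ vanishing at $0$.

\textbf{The logarithm.} Expand $\Delta^{-1/2}$ as a $\Z_r$-linear combination of the products
$$(rh)^n\big((\epsilon-1)(1-z^{2r})\big)^m.$$
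Such a product contributes monomials $ez^d/d$ to $I_j$, where $d$ is odd, $d<r+2r(n+m)$ and $v_r(e)\ge n+2m/(r-1)$. Here $v_r(r)=1$. If $r\nmid d$, the monomial is divisible by $\pi$ unless $n=m=0$. If $r\mid d$, then $n\ge1$ and $d/r\le2(n+m)-1$, so
$$v_r(e)\ge1+\frac{2(n+m-1)}{r-1}\ge1+\frac{d/r-1}{r-1}\ge v_r(d).$$
The last inequality is strict unless $d=r$ or $d=r^2$. Hence $I_j$ has integral coefficients, and
\begin{equation}\label{Ij}
I_j(z)\equiv\frac{z^{2j-1}}{2j-1}+e_{1j}z^r+e_{2j}z^{r^2}\pmod\pi
\end{equation}
with $e_{1j},e_{2j}$ in the residue field of $\Q_r(\xi,\epsilon)$. We take $e_1=e_{11}$ and $e_2=e_{21}$. If $\epsilon\equiv1\pmod r$ and $d=r^2$, then $v_r(e)\ge n+m\ge3$, so $e_2=0$.

\textbf{The point $D$.} The vectors $(z,z^3,\dots,z^{r-2})$ with $z\in k_E$ generate $k_E^g$ additively. Indeed, for $(a_j)\ne0$ the function $\Tr_{k_E/\F_r}\sum_ja_jz^{2j-1}$ is a non-zero polynomial of degree less than $\#k_E$. By \eqref{Ij}, we can therefore find $n_i\in\Z$ and $z_i\in\calO$ such that $\sum n_iz_i\equiv u\pmod\pi$ and
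$$D=\sum n_i[P(z_i)-\infty]$$
has $\log D\equiv\lambda\pmod\pi$. The matrix $(I_j'(i))\equiv(i^{2j-2})$, with $1\le i,j\le g$, is invertible modulo $\pi$. By Hensel's lemma, adding $\sum_{i=1}^g[P(z_i')-P(i)]$ for suitable $z_i'\equiv i\pmod\pi$ makes $\log D=\lambda$. This leaves $\sum n_iz_i$ unchanged modulo $\pi$.

\textbf{The descent map.} Since $(\sqrt\Delta+z^r)(\sqrt\Delta-z^r)=\epsilon(1-z^2)^r$, and the second factor does not vanish at $z=-1$, the function
$$G(z)=\frac{z^r+\sqrt\Delta}{\sqrt\epsilon\,(1+z)^r}$$
is a power series over $\calO$ converging on $|z|\le1$. We have $G(0)=1$ and $1+y=\sqrt\epsilon\,G(z)(1+z^{-1})^r$. As $\delta$ is locally constant, it follows that $\delta(D)$ is represented by $w=\prod G(z_i)^{n_i}$. Modulo $\pi^3$, which divides $r$, we have
$$z^r+\sqrt\Delta\equiv(1+z)^r\big(1+\tfrac12(\epsilon-1)(1-z^r)\big).$$
Thus $G\equiv1-\frac12(\epsilon-1)z^r$, which proves \eqref{formula-a}.

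Finally, suppose $\epsilon\equiv1\pmod r$. We have
$$G^2=\frac{y+1}{y-1}\Big(\frac{1-z}{1+z}\Big)^r,\qquad \frac1x=\sum_{j=1}^g(1-x)^{g-j}+\frac{(1-x)^g}{x}.$$
Together with \eqref{dxdy}, these identities give
$$\frac{dG}{G}=-r\,\frac{dx}{2xy}-\frac{r\,dz}{1-z^2}=-r\sum_{j=1}^g\eta_j+r\,\frac{\Delta^{-1/2}-1}{1-z^2}\,dz.$$
The polynomial $\Delta-1$ is divisible by $r(1-z^2)$. So the primitive of $(\Delta-1)^n/(1-z^2)$ consists of monomials $ez^d/d$ with $r^n\mid e$ and $d<2rn$. They are integral, and they are divisible by $r$ unless $n=1$ and $d=r$. Hence $G\equiv1+r(e_0z^r-\sum_jI_j)\pmod{\pi^r}$ for some $e_0$, which proves \eqref{formula-b}.
\end{proof}

\section{The class group of $\Q(\zeta_{pr})$}

From now on $p,q,r,C$ satisfy the hypotheses of Theorem~\ref{main-theorem}. Let $\zeta$ be a primitive $p$th root of unity, and put
$$F=\Q(\zeta),\qquad L=\Q(\zeta,\xi),\qquad L_0=\Q(\sqrt{-p},\xi).$$
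For $t\in\F_p^*$, let $\sigma_t$ fix $\xi$ and send $\zeta$ to $\zeta^t$. We identify the group $H$ of squares in $\F_p^*$, of order $q$, with $\Gal(L/L_0)$. Since $r\nmid[L:F]$, an element of $F$ which is an $r$th power in $L$ is an $r$th power in $F$.

Write $F_r=F\otimes\Q_r$, $L_r=L\otimes\Q_r$, $\calO_r=\calO_L\otimes\Z_r$, and
$$k=\calO_r/\pi\calO_r=\Z[\zeta]/r\Z[\zeta].$$
The algebra $F_r$ is unramified, so $r$th roots in it are unique when they exist. A bar denotes complex conjugation, an element is \textit{real} if conjugation fixes it, and superscripts $\pm$ denote the eigenspaces of conjugation. Dimensions are taken over $\F_r$ unless another field is indicated.

Let $S$ and $T$ be the sets of primes of $L$ dividing $2pr$ and $2prC$, respectively.

\begin{lemma}\label{primes}
The group $H$ fixes every prime in $T$. There are at most two primes above $r$, and $\#S\le3r-1$.
\end{lemma}

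\begin{proof}
A prime $\ell\ne p$ dividing $2rC$ has order $q$ or $2q$ modulo $p$, and $p$ has ramification index $2q$. So each of the decomposition groups in question contains $H$, the only subgroup of order $q$ in $\Gal(L/\Q)$. It follows that there are at most $2(r-1)$, $r-1$ and $2$ primes above $2$, $p$ and $r$, respectively.
\end{proof}

For $t\in\F_p^*$ put $\kappa_t=(1+\zeta^t)/(1-\zeta^t)$. Then $\bar\kappa_t=-\kappa_t$. Both $\kappa_t$ and
$$\kappa_s-\kappa_t=\frac{2(\zeta^s-\zeta^t)}{(1-\zeta^s)(1-\zeta^t)}\qquad(s\ne t)$$
are units outside $2p$.

\begin{lemma}\label{span}
Let $\theta\in k$ be $\kappa_1^{-1}$ or $\kappa_4-\kappa_1$. Then $\theta$ is not fixed by $H$, and its $H$-conjugates span a space of dimension at least $q-1$.
\end{lemma}

\begin{proof}
In the first case $\sigma_4\theta-\theta$ is a unit. In the second, $\theta$ is a unit whose $H$-conjugates add up to $0$. So $\theta$ is not fixed. As $r$ is a primitive root modulo $q$, the non-trivial simple $\F_r[H]$-module has dimension $q-1$.
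\end{proof}

Let $\calA$ be the $r$-Sylow subgroup of the class group of $L$. Let $W\subseteq L(\emptyset,r)$ be the group of classes whose $r$th roots generate unramified extensions. By class field theory and Kummer theory, $W\cong\Hom(\calA,\mu_r)$ as Galois modules.

\begin{theorem}\label{class-group}
The group $H$ acts trivially on $\calA$, on $W$ and on $L(\emptyset,r)^-$. Moreover,
$$\dim\calA[r]\le(r-1)(\log_rp+3).$$
\end{theorem}

\begin{proof}
The relative class number of an imaginary abelian field is, up to sign and a power of $2$, the number of its roots of unity times the product of the Bernoulli numbers $B_{1,\chi}$ over its odd characters \cite[Theorem 4.17]{Wash}. We show that $B_{1,\chi}$ is an $r$-adic unit for each odd character $\chi$ of $L$, with values in $\overline\Q_r$, which is non-trivial on $H$.

Write $\chi=\phi\omega^j$, where $\phi$ has conductor $p$, $\omega$ is the Teichm\"uller character and $0\le j\le r-2$. Then $B_{1,\chi}$ is integral, and modulo the maximal ideal
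\begin{equation}\label{bernoulli}
B_{1,\chi}\equiv\sum_{m=1}^{p-1}\phi(m)f(m),
\end{equation}
where $f:\Z/r\Z\to\F_r$ satisfies $f(m+p)-f(m)=m^j$. For $j=0$, take $f(m)=m/p$. For $j>0$, the definition gives $B_{1,\chi}=\sum_{m=1}^{p-1}\phi(m)f_1(m)$ with
$$f_1(m)=\frac1r\sum_{n=0}^{r-1}n\,\omega^j(m+np).$$
Since $f_1(m+p)-f_1(m)=\omega^j(m)$, we may take $f$ to be the reduction of $f_1-f_1(0)$.

Write $\phi=\psi\phi_1$ with $\psi^2=1$ and $\phi_1$ of order $q$, and put $e(m)=f(m)+\psi(-1)f(p-m)$. As $\psi(-1)=(-1)^{j+1}$, we have $e(m+p)-e(m)=2m^j$. So $e$ is a non-constant function of $m$ modulo $r$. The sum \eqref{bernoulli} equals $\sum_{m=1}^q\psi(m)e(m)\phi_1(m)$, where $\phi_1(m)$ runs once through the $q$th roots of unity.

Suppose this sum vanishes. The $q$th cyclotomic polynomial is irreducible over $\F_r$, so $\psi(m)e(m)$ is constant for $1\le m\le q$. Since $e$ is not constant, this value is non-zero and $\psi$ is the Legendre symbol. It follows that $\psi(m)$ depends only on $m$ modulo $r$ in this range. Taking $m$ to be a multiple of $r$, we find that all positive integers up to $q/r$ are squares modulo $p$. This is false, as the least non-residue is less than $\sqrt p+1$.

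The relative class numbers of $L$ and $L_0$ therefore have the same $r$-part. Since $r\ne q$, the $r$-part of the class group of $L_0$ is $\calA^H$. Hence $H$ acts trivially on $\calA^-$. The exact sequence
\begin{equation}\label{minus}
1\to\mu_r\to L(\emptyset,r)^-\to\calA^-[r]\to1
\end{equation}
shows that it acts trivially on $L(\emptyset,r)^-$. This group contains $W^-\cong\Hom(\calA^+,\mu_r)$, so $H$ also acts trivially on $\calA^+$, and thus on $\calA$ and $W$.

The field $L_0$ has degree $2(r-1)$ and absolute discriminant $d=p^{r-1}r^{2r-4}$. Each of its ideal classes contains an integral ideal of norm at most $\sqrt d$. So
$$\#\calA\le d\,\zeta_{L_0}(2)\le4^{r-1}d\le(pr^3)^{r-1}.\qedhere$$
\end{proof}

\begin{corollary}\label{invariance}
Let $\beta\in L(T,r)$. Suppose that $\beta\in L(T,r)^-$, or that $\sigma\beta/\beta$ is an $r$th power in $L_r$ for all $\sigma\in H$. Then the class $\beta$ is fixed by $H$ and has a representative in $L_0$.
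\end{corollary}

\begin{proof}
By Lemma~\ref{primes}, $\sigma\beta/\beta\in L(\emptyset,r)$. So it lies in $L(\emptyset,r)^-$ or in $W$, and is fixed by $H$. Its norm to $L_0$ is trivial and is also its $q$th power, so $\sigma\beta/\beta$ is trivial. A power of the norm of $\beta$ is then a representative in $L_0$.
\end{proof}

Put
$$M=\dim\calA[r]+3r,\qquad K=r(M+2)+5.$$
By Lemma~\ref{primes}, \eqref{minus} and the description of $W$,
\begin{equation}\label{selmer}
\dim L(S,r)^-\le M,\qquad \dim\ker\big(L(S,r)\to L_r^*/L_r^{*r}\big)\le M.
\end{equation}
With $l=\log_rp>10$, Theorem~\ref{class-group} gives $K+1\le r^2(l+6)$. Since $r^{l-4}\ge5^{l-4}>324(l+6)$, we obtain
\begin{equation}\label{size}
260(r^2+r+1)(K+1)<p-1,\qquad\text{and in particular}\quad K+2<q-1.
\end{equation}

\section{Divisibility in $J_\epsilon(L)$}

We consider the following data.
\begin{itemize}
\item Elements $\epsilon\in L^*$ and $\epsilon_0\in1+\pi^2\calO_r$, and an $r$th root of $\epsilon/\epsilon_0$ in $L_r$. Multiplying $x$ by this root identifies $\calC_\epsilon$ with $\calC_{\epsilon_0}$ over $L_r$.
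\item A $\Z[\xi]$-submodule $\Gamma\subseteq J_\epsilon(L)$ such that $\delta$ embeds $\Gamma/\pi\Gamma$ in $L(S,r)$.
\item An integer $N\ge1$ and a finite family $(D_t)_{t\in I}$ in $J_{\epsilon_0}(L_r)$, whose differences lie in $\Gamma$, such that $\lambda(t)=r^{-N}\log D_t$ lies in $\calO_r^g$.
\end{itemize}
Proposition~\ref{local}, applied to $\epsilon_0$ in each factor of $L_r$, gives $e_0,e_1,e_2\in k$ and an $\F_r$-linear map $\wp:k\to k$. For $n\in\F_r^I$ write $\lambda(n)=\sum n_t\lambda(t)\in k^g$.

\begin{theorem}\label{global}
In each of the following two cases there is a subspace $V\subseteq\F_r^I$ of codimension at most $K$ with the stated property.
\begin{enumerate}
\item[{\rm(a)}] If $\epsilon_0\in\Q_r(\xi)$ and $\epsilon_0\not\equiv1\pmod{\pi^3}$, then $\lambda_1(n)$ is real for all $n\in V$.
\item[{\rm(b)}] If $\epsilon_0\equiv1\pmod r$, then for each $n\in V$ there is $u\in k$ such that $u+e_1u^r=\lambda_1(n)$ and $e_0u^r-\sum_j\lambda_j(n)$ is real.
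\end{enumerate}
\end{theorem}

\begin{proof}
Let $\Gamma'$ and $\Lambda$ be the quotients of $\Gamma$ and $J_{\epsilon_0}(L_r)$ by their torsion subgroups, and let
$$Y=\ker\big(\Gamma'/r^N\Gamma'\to\Lambda/r^N\Lambda\big).$$
As $\Gamma'$ and $\Lambda$ are torsion-free, $Y[\pi]$ is isomorphic to the kernel of $\Gamma'/\pi\Gamma'\to\Lambda/\pi\Lambda$. An element of this kernel comes from a class in $\Gamma/\pi\Gamma$ whose image in $L_r^*/L_r^{*r}$ lies in $\delta(J_{\epsilon_0}(L_r)_{\rm tors})$. The latter group has dimension at most $2$, so $\dim Y[\pi]\le M+2$ by \eqref{selmer}. Hence every subgroup of the finite $r$-group $Y$ is generated by $(r-1)(M+2)$ elements.

We now impose five conditions on $n\in\Z^I$ in turn. Each defines a subgroup of the previous group, and we bound the number of generators of the quotient.
\begin{enumerate}
\item We require $\sum n_t=0$. This costs one generator, and gives $D_n=\sum n_tD_t\in\Gamma$.
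\item We require $\lambda_1(n)\in\wp(k)$. This costs at most $\dim\ker\wp\le4$. Choose $u_n\in k$, additively in $n$, with $\wp(u_n)=\lambda_1(n)$. By Proposition~\ref{local}, $\sum n_t\lambda(t)$ is the logarithm of a local point, so $D_n$ defines an element of $Y$.
\item We require this element to vanish. This costs at most $(r-1)(M+2)$. We can now choose $D_n'\in\Gamma$, additively in $n$, with $\log D_n'=\sum n_t\lambda(t)$.
\item Put $m=3$ in case (a) and $m=r$ in case (b). Let $w_n$ be the right side of \eqref{formula-a} or \eqref{formula-b}, respectively, for $\epsilon_0$, $u_n$ and $\log D'_n$. We require $\delta(D_n')=w_n$ in $L_r^*/L_r^{*r}(1+\pi^m\calO_r)$. Both sides are homomorphisms in $n$. By Proposition~\ref{local}, their quotient lies in the image of the local torsion, so this costs at most $2$.
\item We require the minus component of $\delta(D_n')\in L(S,r)$ to be trivial. This costs at most $M$, by \eqref{selmer}.
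\end{enumerate}
The total is at most $K$. Let $V$ be the image of the final subgroup in $\F_r^I$.

For $n$ in the final subgroup, $w_n/\bar w_n$ lies in $L_r^{*r}(1+\pi^m\calO_r)$. An $r$th power which is congruent to $1$ modulo $\pi$ is congruent to $1$ modulo $\pi^r$. Hence $w_n\equiv\bar w_n\pmod{\pi^m}$. In case (b), this is the assertion. In case (a) it says that $u_n^r$ is real, because $\epsilon_0-1$ is a non-zero $\F_r$-multiple of the real element $\pi^2$ modulo $\pi^3$. As $k$ is reduced, $u_n$ is real. So is $\wp(u_n)=\lambda_1(n)$, since $e_1,e_2\in\F_r$.
\end{proof}

The next lemma produces such data from an $H$-orbit. It is the reason that our bounds do not depend on $C$.

\begin{lemma}\label{orbit}
Let $\epsilon_0\in1+\pi^2\Z_r[\xi]$ and $(x_0,y_0)\in\calC_{\epsilon_0}(\Q_r(\xi))$, with $x_0$ a unit. Suppose $y_1\in L$ satisfies $1-y_1^2\in L(T,r)$ and $y_1\equiv y_0\pmod{r\pi^2\calO_r}$. For $t\in H$, let $P_t\in\calC_{\epsilon_0}(L_r)$ be the point with $y=\sigma_ty_1$ and $x\equiv x_0\pmod{\pi^2}$. Then there are $\epsilon$, an $r$th root of $\epsilon/\epsilon_0$, and $\Gamma$ as above, such that all the classes $[P_t-P_{t'}]$ lie in $\Gamma$.
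\end{lemma}

\begin{proof}
The points $P_t$ exist and are unique, because the $r$th power map is a bijection from $1+\pi^2\calO_r$ to $1+r\pi^2\calO_r$. In particular $P_t=\sigma_tP_1$. By Corollary~\ref{invariance}, $1-y_1^2=\epsilon x_1^r$ with $\epsilon\in L_0$ and $x_1\in L$.

The element $\varrho=x(P_1)/x_1$ is an $r$th root of $\epsilon/\epsilon_0$. By Lemma~\ref{primes}, $H$ acts trivially on $\mu_r(L_r)$. So $\sigma\mapsto\sigma\varrho/\varrho$ is a homomorphism from $H$ to $\mu_r(L_r)$, and it must be trivial. The identification given by $\varrho$ therefore takes the global point $\sigma_t(x_1,y_1)$ to $P_t$.

Let $\Gamma$ be the kernel of $\Sigma=\sum_{\sigma\in H}\sigma$ on $J_\epsilon(L)$. It contains the classes $[P_t-P_{t'}]$. If $D=\pi D'$ lies in $\Gamma$, with $D'\in J_\epsilon(L)$, then $qD=\pi(q-\Sigma)D'\in\pi\Gamma$, so $D\in\pi\Gamma$. Thus $\delta$ embeds $\Gamma/\pi\Gamma$ in $L(T,r)$. The classes in its image have trivial norm to $L_0$. As $H$ fixes every prime of $T$, they lie in $L(\emptyset,r)$.
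\end{proof}

\section{Congruences modulo $r^2$}

Let $(a,b,c)$ be a non-trivial primitive solution of \eqref{main-equ}. Then $a$, $b$ and $a\pm b$ are non-zero. After exchanging $a$ and $b$ if necessary, we assume $r\nmid a$. Put
$$s=b/a,\qquad\alpha_t=a+\zeta^tb\quad(t\in\F_p).$$
The $\alpha_t$ are pairwise coprime outside $p$ and have product $Cc^r$, so they lie in $L(T,r)$. For $t\ne0$, a prime dividing $\alpha_t$ lies above $p$ or above a prime $\ell\equiv1\pmod p$. Hence these $\alpha_t$ lie in $L(S,r)$ and are units at $r$.

For a unit $\beta$ of $\Z[\zeta]\otimes\Z_r$, define the Fermat quotient
$$\partial\beta=\frac1r\Big(\frac{\beta^r}{\sigma_r\beta}-1\Big)\in k.$$
The map $\partial$ is a homomorphism which commutes with the $\sigma_t$ and vanishes on $r$th powers.

\begin{proposition}\label{congruence}
One of the following holds:
$$\text{\rm(I)}\ \ r^2\mid b,\qquad\text{\rm(II)}\ \ r^2\mid a-b,\qquad\text{\rm(III)}\ \ r^2\mid a+b.$$
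\end{proposition}

\begin{proof}
Let $\rho\in\F_r(X)$ be the reduction of
$$\frac{(1+sX)^r-1-sX^r}{r(1+sX^r)},$$
and put $\Psi(X)=\rho(X)-\rho(1/X)$. Then $\partial(\alpha_1/\alpha_{-1})=\Psi(\zeta)$, and this is fixed by $H$ by Corollary~\ref{invariance}. So $\Psi(X)-\Psi(X^4)$ vanishes at all primitive $p$th roots of unity in $\overline\F_r$. Its degree is at most $10r<p-1$, so it is zero. Comparing degrees shows that $\Psi$ is constant, and $\Psi(1/X)=-\Psi(X)$ then gives $\rho(X)=\rho(1/X)$.

If $r\mid s$, then $\rho=-(s/r)X^r$, so $r^2\mid s$. Otherwise $\rho'(0)=s\ne0$, and $\rho$ has exactly one pole, namely $-1/s$. The symmetry gives $s^2\equiv1\pmod r$. It also gives $\rho(\infty)=\rho(0)=0$, that is, $s^{r-1}\equiv1\pmod{r^2}$. Hence $s\equiv\pm1\pmod{r^2}$.
\end{proof}

\section{Proof of Theorem~\ref{main-theorem}}

We keep the notation of the previous section and derive a contradiction in each case of Proposition~\ref{congruence}.

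\subsection{Case (I)}

Here $\alpha_t/a\equiv1\pmod{r^2}$ is an $r$th power in $L_r$. By Corollary~\ref{invariance}, the class of $\alpha_t$ is that of $\alpha_1$ for $t\in H$, and that of $\alpha_{-1}$ for $t\in-H$. For integers $2\le t\le130(K+1)+1$, put
$$y_0=\kappa_1^{-1},\qquad y_t=y_0\,\frac{1-s\zeta^t}{1+s\zeta^t},\qquad\text{so that}\quad1-y_t^2=\frac{4\zeta}{(1+\zeta)^2}\cdot\frac{\alpha_{t-1}\alpha_{t+1}}{\alpha_t^2}.$$
The class of the last factor is $(\alpha_1/\alpha_{-1})^m$ with $|m|\le2$. So the class of $1-y_t^2$ in $F^*/F^{*r}$ takes at most five values. We call it the \textit{colour} of $t$.

\textbf{Points of one colour.} Let $I$ be the set of $t$ of one colour, represented by $\epsilon\in F^*$. For $t\in I$ there is a point $P_t\in\calC_\epsilon(F)$ with $y$-coordinate $y_t$. Choose a unit $x_0\in\Z[\zeta]\otimes\Z_r$ with $x_0^r\equiv1-y_0^2\pmod r$. Put $\epsilon_0=(1-y_0^2)/x_0^r$ and $Q=(x_0,y_0)$. Since $y_t\equiv y_0\pmod{r^2}$, the quotient $\epsilon/\epsilon_0$ has an $r$th root in $F_r$. Under the resulting identification, uniqueness of $r$th roots in $F_r$ gives $x(P_t)\equiv x_0\pmod r$.

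As $\epsilon\in L(S,r)$, we can apply Theorem~\ref{global}(b) with $\Gamma=J_\epsilon(L)$, $D_t=[P_t-Q]$ and $N=v_r(s)-1$. By Lemma~\ref{tangent}, there is $e\in k^*$ such that $\lambda_j(t)=e\,x_0(1-x_0)^{g-j}\zeta^t$ in $k$. For $n\in\F_r^I$, put $\Theta_n(X)=\sum n_tX^t$ and $\theta=\Theta_n(\zeta)$. Then
$$\lambda_1(n)=A\theta,\qquad\sum_j\lambda_j(n)=B\theta,$$
where $A=ex_0(1-x_0)^{g-1}$ and $B=e(1-(1-x_0)^g)$. In $k$ we have $(1-x_0)^r=y_0^2$, so $A$ is a unit and $B^r=e^r(1-y_0^{r-1})$. Since $y_0^r-y_0=\kappa_r^{-1}-\kappa_1^{-1}$ is a unit, $B$ is a unit too.

Thus for each $n\in V$ there is $u\in k$ such that
\begin{equation}\label{system}
A\theta=u+e_1u^r,\qquad d=\bar d,\quad\text{where}\quad d=-\frac BA\,u+\Big(e_0-\frac BA\,e_1\Big)u^r.
\end{equation}
Fix a ring homomorphism $k\to\overline\F_r$, and consider the image of $(u^{r^i},\bar u^{r^i})_{0\le i\le3}$ in $\overline\F_r^{\,8}$. It satisfies the three linear equations $d^{r^i}=\bar d^{\,r^i}$ with $0\le i\le2$. Their coefficients do not depend on $n$. They are independent, being triangular in $u,u^r,u^{r^2}$ with non-zero diagonal. So this image lies in a fixed $\overline\F_r$-subspace of dimension $5$. By \eqref{system}, the image of $(\theta^{r^i},\bar\theta^{r^i})_{0\le i\le2}$ is a fixed linear function of it.

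It follows that, for any six vectors in $V$ with polynomials $\Theta_1,\dots,\Theta_6$, the Laurent polynomial
\begin{equation}\label{det}
\det\big(\Theta_i(X^m)\big)_{1\le i\le6,\ m\in\{\pm1,\pm r,\pm r^2\}}
\end{equation}
vanishes at every primitive $p$th root of unity in $\overline\F_r$.

\textbf{Choice of six vectors.} Divide the range of $t$ into $26$ intervals of $5(K+1)$ integers. Each interval contains $K+1$ integers of one colour, and so supports a non-zero vector of the space $V$ for that colour. Six of these vectors belong to the same colour. Number their polynomials $\Theta_1,\dots,\Theta_6$ from left to right.

Let $m_i^-$ and $m_i^+$ be the least and greatest exponents in $\Theta_i$. The greatest exponent $d(i,m)$ in $\Theta_i(X^m)$ is $mm_i^+$ for $m>0$ and $mm_i^-$ for $m<0$. For $i<i'$, the difference $d(i',m)-d(i,m)$ is strictly increasing in $m$. Hence the term of \eqref{det} which matches $i$ and $m$ in increasing order has strictly greater degree than all the others, and \eqref{det} is not zero.

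All the exponents in \eqref{det} have absolute value less than $130(K+1)(r^2+r+1)$. By \eqref{size}, it has fewer than $p-1$ non-zero roots. This is a contradiction.

\subsection{Case (II)}

Put $\tau=(a-b)/(a+b)$ and $y_1=\tau\kappa_1^{-1}$. Then
$$1\pm y_1=\frac{2\alpha_{\pm1}}{(1+\zeta^{\pm1})\alpha_0},$$
so $1-y_1^2\in L(T,r)$. Apply Lemma~\ref{orbit} with $\epsilon_0=1$ and $Q=(x_0,y_0)=(1,0)$. Take $D_t=[P_t-Q]$ for $t\in H$, and $N=v_r(\tau)-1$. By Lemma~\ref{tangent},
$$\lambda(t)\equiv(0,\dots,0,e\kappa_t^{-1})\pmod\pi,\qquad e\in\F_r^*.$$
In particular $\lambda_1(t)=0$ in $k$, since $g\ge2$.

Let $V$ be as in Theorem~\ref{global}(b), let $n\in V$, and put $\theta=\sum n_t\kappa_t^{-1}$. Then $e_0u^r-e\theta$ is real for some $u$ with $u+e_1u^r=0$. As $\bar\theta=-\theta$, we get
$$2e\theta=e_0u^r-\bar e_0\bar u^r.$$
The solutions of $u+e_1u^r=0$ in $k$ form a space of dimension at most $2$. So the $\kappa_t^{-1}$ with $t\in H$ span a space of dimension at most $K+2$. This contradicts Lemma~\ref{span} and \eqref{size}.

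\subsection{Case (III)}\label{case-three}

Put $\tau=(a+b)/(a-b)$ and $\nu=v_r(\tau)\ge2$. We have
$$1+\tau\kappa_t=\frac{2\alpha_t}{(a-b)(1-\zeta^t)}.$$
Corollary~\ref{invariance}, applied to $\alpha_1/(1-\zeta)$, gives for each $t\in H\setminus\{1\}$ an element $\gamma_t\in F$ with $\gamma_t^r=(1+\tau\kappa_t)/(1+\tau\kappa_1)$. Taking the unique $r$th root in $F_r$, we find
\begin{equation}\label{gamma}
\gamma_t-1=w_t\big(1+w_t/2+O(r^2)\big),\qquad w_t=\frac\tau r(\kappa_t-\kappa_1).
\end{equation}
We also have
$$\prod_{i=0}^{r-1}(\gamma_t-\xi^i)=\gamma_t^r-1=\frac{(1-\zeta)(\kappa_t-\kappa_1)}2\cdot\frac{\alpha_0}{\alpha_1}.$$
Let $v\notin T$ be a prime of $L$. If $v\mid\alpha_1$, every $\gamma_t-\xi^i$ has valuation $-v(\alpha_1)/r$. Otherwise $\gamma_t$ is integral at $v$ and at most one factor on the left is a non-unit, so each factor has valuation divisible by $r$. Therefore
\begin{equation}\label{ratios}
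\frac{\gamma_t-\xi^i}{\gamma_{t'}-\xi^j}\in L(T,r)\qquad\text{for all }t,t'\in H\setminus\{1\}\text{ and all }i,j.
\end{equation}

\textbf{Case $\nu=2$.} Put $\beta=(\gamma_{16}-1)/(\gamma_4-1)$. By \eqref{ratios} and Corollary~\ref{invariance}, $\partial(\beta/\bar\beta)$ is fixed by $H$. As $\bar w_t=-w_t$, \eqref{gamma} gives
$$\beta/\bar\beta\equiv1+\frac\tau r(\kappa_{16}-\kappa_4)\pmod{r^2}.$$
So $\partial(\beta/\bar\beta)$ is a non-zero $\F_r$-multiple of $\sigma_{4r}(\kappa_4-\kappa_1)$. This contradicts Lemma~\ref{span}.

\textbf{Case $\nu\ge3$.} Let
$$\mu(X)=\frac{(X-\xi^3)(\xi^6-\xi^2)}{(X-\xi^2)(\xi^6-\xi^3)}.$$
This transformation sends $\xi^3,\xi^6,\xi^2$ to $0,1,\infty$, and $\mu(1)=\xi+\xi^{-1}$. Put $y_1=2\mu(\gamma_4)-1$ and $y_0=2\mu(1)-1$. By \eqref{ratios},
$$1-y_1^2=4\mu(\gamma_4)(1-\mu(\gamma_4))\in L(T,r).$$
From $\mu(1)^2=4+\pi^2$ we get $1-y_0^2\equiv-8-3\pi^2\pmod{\pi^3}$. So $Q=(-8,y_0)$ lies on $\calC_{\epsilon_0}$, where
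$$\epsilon_0=\frac{1-y_0^2}{(-8)^r}\equiv1+\frac38\pi^2\pmod{\pi^3}.$$
The quotient $\mu'(1)/\mu(1)=(1-\xi^3)^{-1}-(1-\xi^2)^{-1}$ is a unit times $\pi^{-1}$. By \eqref{gamma}, there is a unit $e'\in\Z_r[\xi]$ with
$$\pi(y_1-y_0)=e'r^{\nu-1}(\kappa_4-\kappa_1)(1+O(\pi)).$$
In particular $y_1\equiv y_0\pmod{r\pi^2}$, and Lemma~\ref{orbit} applies.

Take $D_t=\pi[P_t-Q]$ for $t\in H$, and $N=\nu-2$. For $f=(1-x)^{g-1}$ we have $(xf)'(-8)=9^{g-2}(4r-3)$, which is prime to $r$. The second formula of Lemma~\ref{tangent} now shows that $\lambda(t)\in\calO_r^g$ and that
$$\lambda_1(t)\equiv e\,\sigma_t(\kappa_4-\kappa_1)\pmod\pi,\qquad e\in\F_r^*.$$
Conjugation therefore changes the sign of $\lambda_1(n)$ for every $n$. By Theorem~\ref{global}(a), $\lambda_1(n)$ is real for $n\in V$, so it vanishes on $V$. The $H$-conjugates of $\kappa_4-\kappa_1$ thus span a space of dimension at most $K$. This contradicts Lemma~\ref{span} and \eqref{size}, and completes the proof of Theorem~\ref{main-theorem}. \qed

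\section{Proof of Corollary~\ref{dickson}}

Dickson's conjecture asserts that finitely many integral linear polynomials with positive leading coefficients are simultaneously prime infinitely often, provided their product has no fixed prime divisor.

Choose a class $q_0\not\equiv1,-1/2\pmod r$ such that $-q_0$ is a quadratic non-residue. This is possible for $r\ge7$, since there are at least three non-residues; for $r=5$ take $q_0=3$. Let $m$ run through the progression $2m+1\equiv q_0\pmod r$. The product $m(2m+1)(4m+3)$ is prime to $r$, and it is prime to any other given prime $\ell$ when $m\equiv-1\pmod\ell$. So $m$, $q=2m+1$ and $p=4m+3$ are simultaneously prime infinitely often.

For large such $m$, we have $q\equiv3\pmod4$, and quadratic reciprocity gives $\left(\frac rq\right)=\left(\frac{-q}r\right)=-1$. As $q-1=2m$ and $r\not\equiv-1\pmod q$, it follows that $r$ is a primitive root modulo $q$. Theorem~\ref{main-theorem} applies as soon as $p>\max(r^{10},|C|)$. \qed

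\end{document}
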